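# Bubble towers and a Weyl–Kac formula for the degree of Toda and sinh-Poisson systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a priori bounds and compute the Leray–Schauder degree for the mean field Toda system on a closed surface. The result covers every symmetrizable generalized Cartan matrix, arbitrary singular sources and all non-critical parameters. It also covers the asymmetric sinh-Poisson equation with any intensity ratio. The generating series of the degree is a product of powers of Weyl–Kac numerators, each of which counts towers of singular Liouville bubbles with sign.

## 1. Introduction

Let $M$ be a closed connected Riemannian surface of area one, with Euler characteristic $\chi$ and mean-zero Green function $G$. Let $S\subset M$ be finite, let $\gamma_p\in(-1,\infty)^n$ for $p\in S$, and put
$$h_i=h_i^*\exp\Big(-4\pi\sum_{p\in S}\gamma_{p,i}G(\cdot,p)\Big),\qquad h_i^*>0\text{ smooth}.$$
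For $\rho\in(0,\infty)^n$ we study
$$-\Delta u_i=\sum_{j=1}^n a_{ij}\rho_j\Big(\frac{h_je^{u_j}}{\int_Mh_je^{u_j}}-1\Big),\qquad \int_Mu_i=0.\tag{1.1}$$
Inverting $-\Delta$ turns (1.1) into a compact fixed point equation for continuous mean-zero functions. When the solutions are bounded, $\deg(\rho)$ denotes the Leray–Schauder degree on a large ball.

Throughout, $A=(a_{ij})$ satisfies $a_{ii}=2$, $a_{ij}\le0$ for $i\ne j$, and $d_ia_{ij}=d_ja_{ji}$ for some $d_i>0$. We also assume one of the following:

- **(C)** All $a_{ij}$ are integers, so $A$ is a symmetrizable generalized Cartan matrix.
- **(S)** $a_{ij}a_{ji}\ge4$ for all $i\neq j$.

### Previous results

For $n=1$ the degree was computed by Chen and Lin [CL]. Partial results in rank two are in [LLWY, LLYZ] and in work of Lee, Lin and Yan described in [LLWYZ1]. The $SU(3)$ case was recently settled by Lee, Li, Wei, Yang and Zhang, both without sources [LLWYZ1] and with sources [LLWYZ2]. Hu, Wang and Zhang [HWZ] treat $SU(3)$ on surfaces with boundary. For the sinh-Gordon equation the degree is known when one parameter is below $16\pi$ [JWY]. Existence in positive genus for $SU(3)$ and sinh-Gordon was proved variationally in [BJMR]. To my knowledge, no complete degree formula was known for any indecomposable matrix above other than $A_1$ and $A_2$.

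A priori bounds were known for particular types, including $A_n,B_n,C_n,G_2$ [LWYZ, LYZ] and some affine types [JWY, CNY]. Nie [N] determined the local masses for all finite types when the coefficients are constant. For the asymmetric sinh-Poisson equation with a general intensity ratio, compactness was known in restricted parameter ranges [J, RZ].

### New results

Vector inequalities are componentwise. We write $|m|=\sum|m_i|$, $\mathbf 1=(1,\dots,1)$ and $\theta_p=\mathbf 1+\gamma_p$. For $\theta\in(0,\infty)^n$ and $m\in\mathbb R^n$ put
$$v(m)=\theta-Am,\qquad s_i\cdot m=m+v_i(m)e_i .$$
These affine reflections define an action, depending on $\theta$, of a Coxeter group $W$ with length function $\ell$. In case (C), $W$ is the Weyl group. In case (S), it is the free product of $n$ groups of order two. We use the following standard fact ([K, §3.11–3.13], [BB, §4.1–4.3]):
$$v_i(w\cdot0)\neq0,\qquad\text{and}\qquad v_i(w\cdot0)<0\iff \ell(s_iw)<\ell(w).\tag{1.2}$$
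In particular $w\mapsto w\cdot0$ is injective.

Let $\mathcal M(\theta)\subset[0,\infty)^n$ be the set of possible local blow-up masses, in units of $4\pi$, at a source of strength $\theta-\mathbf 1$. The precise definition is Definition 2.1. This set contains $0$ and depends only on $A$ and $\theta$.

**Theorem A.** *The set $\mathcal M(\theta)$ is locally finite and contains $W\cdot0$. In case (C), $\mathcal M(\theta)\subset W\cdot0+\mathbb Z^n$.*

Let $\Sigma$ be the set of sums of one element of $\mathcal M(\theta_p)$ for each $p\in S$ and finitely many elements of $\mathcal M(\mathbf 1)$. It is locally finite. Call $\rho$ *critical* if some $m\in\Sigma$ satisfies $4\pi m\le\rho$ with equality in at least one coordinate.

The critical set is a locally finite union of pieces of hyperplanes. In case (C) with integer sources, $\rho$ is non-critical whenever no $\rho_i$ lies in $4\pi\mathbb N$. We do not claim that blow-up occurs at every critical $\rho$.

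Formal series $\sum c(m)x^m$ with locally finite support in $[0,\infty)^n$ form a ring, in which series with constant term $1$ are invertible. Define
$$N_\theta(x)=\sum_{w\in W}(-1)^{\ell(w)}x^{w\cdot0}.$$

**Theorem B.** *If $\rho$ is non-critical, the solutions of (1.1) are uniformly bounded, and*
$$\deg(\rho)=\sum_{4\pi m<\rho}c(m),\qquad\text{where}\qquad\sum_mc(m)x^m=N_{\mathbf 1}(x)^{\chi-|S|}\prod_{p\in S}N_{\theta_p}(x).$$

For $A_1$ and $A_2$ this is the formula of [CL] and [LLWYZ2].

**Corollary C.** *In case (C), suppose that $\chi\le0$ and that all $\gamma_{p,i}$ are nonnegative integers. If no $\rho_i$ lies in $4\pi\mathbb N$, then $\deg(\rho)\geq1$, so (1.1) has a solution. This includes $SU(n+1)$ for all $n$, all other simple Lie algebras, and all affine Toda systems.*

**Corollary D.** *Let $\tau>0$ and $S=\emptyset$. For $(\Lambda_1,\Lambda_2)\in(0,\infty)^2$ outside a locally finite union of half-lines, the solutions of*
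$$-\Delta u=\Lambda_1\Big(\frac{h_1e^{u}}{\int h_1e^u}-1\Big)-\tau\Lambda_2\Big(\frac{h_2e^{-\tau u}}{\int h_2e^{-\tau u}}-1\Big),\qquad\int u=0,$$
*are bounded. The degree is the sum of the coefficients of $x^ay^b$ with $8\pi a<\Lambda_1$ and $8\pi b<\tau^2\Lambda_2$ in*
$$\Big[\sum_{k\in\mathbb Z}x^{k^2+k(k-1)/\tau}\big(y^{k^2+\tau k(k+1)}-y^{(k-1)^2+\tau k(k-1)}\big)\Big]^{\chi}.$$
*For the sinh-Gordon equation, $\tau=1$, this holds whenever $\Lambda_1,\Lambda_2\notin8\pi\mathbb N$, and the bracket equals $\sum_{j\in\mathbb Z}(-1)^jx^{j(j+1)/2}y^{j(j-1)/2}$.*

### Method

The starting point is Figueroa's construction [F], which builds on [GP, PR]. There a small hole acts as a source of adjustable strength. Around it one stacks singular Liouville bubbles whose exponents obey
$$\alpha_{j+1}=(\alpha_j+2)\tau^{\pm1}+2.$$
Only the radial modes of the bubbles matter, even though the domain has no symmetry.

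This recursion is the action of the reflections $s_i$. We show that there is a tower for each $w\in W$, with total index $(-1)^{\ell(w)}$ (§3). We then show that these radial towers determine the whole degree (§§4–5). In [F] the non-radial modes are removed by non-resonance. Here they are removed at the level of the degree, by a circle action.

We also borrow the symmetrization of [OS], the use of monodromy for mass quantization [LWYZ, LYZ], and Witten's deformation by a Morse function [W]. Interpolation of Green operators and a localization product formula also appear, for $SU(3)$, in [HWZ].

## 2. Local masses

**Definition 2.1.** Let $\Omega\subset\mathbb R^2$ be a disc centred at $0$. A *$\theta$-sequence* is a sequence $\mu^k=(\mu_i^k)$, bounded in $L^1(\Omega)^n$, such that $|x|^{2-2\theta_i}\mu_i^k$ is continuous and
$$\mu_i^k(x)=|x|^{2\theta_i-2}\exp\Big(f_i^k(x)-2\sum_ja_{ij}\int_\Omega\log|x-y|\,\mu_j^k(y)\,dy\Big),\tag{2.1}$$
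where $\nabla f_i^k$ is bounded on compact subsets of $\Omega$, uniformly in $k$. The set $\mathcal M(\theta)$ consists of all vectors $\nu(\{0\})$, where $\nu$ is a weak limit of a $\theta$-sequence.

This class is preserved by restriction to smaller concentric discs, and by the blow-up $\mu^k\mapsto r_k^2\mu^k(r_k\,\cdot)$ with $r_k\to0$. Restriction to a disc avoiding $0$ gives a $\mathbf 1$-sequence.

We use two standard tools. The first is the Brezis–Merle estimate [BM], a consequence of Jensen's inequality.

**(BM)** Given $C_0$ and $p<\infty$, there is $\varepsilon>0$ such that $\exp\big(C_0\int|\log|x-y||\,d\sigma(y)\big)$ is bounded in $L^p$ of a bounded domain, uniformly over positive measures $\sigma$ on that domain of mass at most $\varepsilon$.

The second is a Pohozaev identity. Let $Y\in C^1_c(\Omega;\mathbb R^2)$, with $Y(0)=0$ unless $\theta=\mathbf 1$. Expanding $\sum_id_i\int\operatorname{div}(\mu_iY)=0$ and symmetrizing gives
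$$\sum_id_i\int\Big(\operatorname{div}Y+2(\theta_i-1)\frac{Y\cdot x}{|x|^2}+Y\cdot\nabla f_i\Big)\mu_i=\sum_{i,j}d_ia_{ij}\iint\frac{(Y(x)-Y(y))\cdot(x-y)}{|x-y|^2}\mu_i(x)\mu_j(y).\tag{2.2}$$
Put $B(m)=\sum d_ia_{ij}m_im_j$ and
$$P(m)=B(m)-2\sum d_i\theta_im_i=-\sum d_im_i(\theta_i+v_i(m)).$$

**Lemma 2.2.** *Let $\mu^k$ be a $\theta$-sequence converging weakly on $\overline\Omega$ to $\nu$.*

*(a) There is $\varepsilon_0(A,\theta)>0$ such that, if $\int_{B_r}|\mu^k|\le\varepsilon_0$, then $\mu_i^k\le C|x|^{2\theta_i-2}$ on $B_{r/2}$. The constant depends only on $A,\theta,r,\Omega$ and the bounds in Definition 2.1.*

*(b) Every $m\in\mathcal M(\theta)$ satisfies $P(m)=0$. If $m\ne0$, then $v_i(m)\le-\theta_i$ and $m_i\ge\theta_i$ for some $i$.*

*(c) The measure $\nu$ has finitely many atoms in $\Omega$. Along a subsequence, $e^{f_i^k}\to g_i$ locally uniformly, with $g_i>0$ or $g_i\equiv0$. Off the atoms, $\nu_i$ has density*
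$$g_i|x|^{2\theta_i-2}\exp\Big(-2\sum_ja_{ij}\int\log|x-y|\,d\nu_j(y)\Big).$$
*If $\nu$ has an atom in $\Omega$, then $g_i\equiv0$ for some $i$.*

*Proof.* The potentials in (2.1) are bounded in $L^1$. By Jensen's inequality and the gradient bound, the $f_i^k$ are therefore locally bounded above.

(a) By (BM) and Hölder's inequality, $\mu^k$ is bounded in $L^\kappa(B_{3r/4})$ for some $\kappa>1$. Hence the potentials are bounded on $B_{r/2}$.

(b) In (2.2) take $Y=\eta(x/r)x$, where $\eta$ is supported in $B_2$ and equals $1$ on $B_1$. The kernel on the right is bounded uniformly in $r$. It equals $1$ on $B_r\times B_r$, and it is $O(\sqrt r)$ if either point lies outside $B_{\sqrt r}$. Letting $k\to\infty$ and then $r\to0$ gives $P(m)=0$. If $m\neq0$, it follows that $\theta_i+v_i(m)\le0$ for some $i$. Then $2m_i\ge(Am)_i\ge2\theta_i$.

(c) By (b) there are finitely many atoms. By (a) the potentials converge locally uniformly away from them, which gives the density.

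Suppose there is an atom $m$, say at $0$, and choose $i$ with $v_i(m)<0$. If $g_i>0$, the mean over $|x|=r$ of the logarithm of $|x|^2$ times the density is $(2v_i(m)+o(1))\log r$. This tends to $+\infty$ as $r\to0$. By Jensen's inequality the density is then not integrable, a contradiction. ∎

**Lemma 2.3.** *If $m\ge0$ and $v_i(m)\le0$ for all $i\in J$, then $B$ is positive definite on $\mathbb R^J$. Hence in case (C) the submatrix $A_J$ is of finite type and $W_J=\langle s_i:i\in J\rangle$ is finite. In case (S), $|J|\le1$.*

*Proof.* For $i\in J$ we have $(A_Jm_J)_i\ge(Am)_i\geq\theta_i>0$, and so $m_i>0$. For $\delta=\sum_{i\in J}m_it_ie_i$,
$$B(\delta)=\sum_{i\in J}d_im_i(A_Jm_J)_i\,t_i^2-\frac12\sum_{i\ne j\in J}d_ia_{ij}m_im_j(t_i-t_j)^2.$$
This is positive unless $\delta=0$. ∎

A *bubble* is a finite nonnegative vector measure $\nu$ on $\mathbb R^2$ made of three parts:

- a central atom $m'\in\mathcal M(\theta)$ at $0$, possibly zero;
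- finitely many side atoms $m^a\in\mathcal M(\mathbf 1)\setminus\{0\}$ at points $a\neq0$;
- densities, smooth off the atoms and the origin, of the form
$$\mu_i=c_i|x|^{2\theta_i-2}\exp\Big(-2\sum_ja_{ij}\int\log\frac{|x-y|}{1+|y|}\,d\nu_j(y)\Big),\qquad c_i\ge0.$$

Write $m=\nu(\mathbb R^2)$ and $J=\{i:c_i>0\}$. For $i\in J$, the mean of $\log(|x|^2\mu_i)$ over $|x|=r$ is $(2v_i(m)+o(1))\log r$ as $r\to\infty$. Integrability therefore gives
$$v_i(m)\le0\qquad(i\in J).\tag{2.3}$$

**Lemma 2.4.** *Every nonzero $m\in\mathcal M(\theta)$ is the total mass of a bubble with $m'\ne m$. If $\theta=\mathbf 1$, we can also arrange that $|m^a|\le|m|/2$ for all side atoms.*

*Proof.* After a sufficiently slow blow-up, we may assume $\mu^k\to m\delta_0$ on $\overline B_2$. Fix a small $\varepsilon>0$.

If $\theta\ne\mathbf 1$, choose $r_k\to0$ with $\int_{B_{r_k}}|\mu^k|=|m|-\varepsilon$. If $\theta=\mathbf 1$, choose $r_k$ so that the largest mass of a disc of radius $r_k$ is $|m|-\varepsilon$, and translate such a disc to be centred at $0$. These translations tend to zero. From now on we work on $B_1$.

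Let $\nu$ be a vague limit of $r_k^2\mu^k(r_k\,\cdot)$. The rescaled $f_i^k$ have gradients tending to zero, and $\log\frac{|x-y|}{1+|y|}\to0$ as $y\to\infty$. So $\nu$ is a bubble, by Lemma 2.2 and elliptic regularity. Its central atom has size at most $|m|-\varepsilon$. If $\theta=\mathbf 1$, the same holds for every atom.

Put $\tilde m=\nu(\mathbb R^2)\le m$. Blowing up at the scale $r_kR_k$, with $R_k\to\infty$ slowly, shows that $\tilde m\in\mathcal M(\theta)$. We claim that $\tilde m=m$.

The mass outside $B_{r_k}$ is at most $2\varepsilon$ for large $k$. Apply Lemma 2.2(a) to the disc $B(x,|x|/2)$, rescaled to unit size. This gives $|x|^2|\mu^k(x)|\le C$ for $2r_k\le|x|\le1/4$, with $C$ independent of $\varepsilon$. Hence, for $R$ large and $Rr_k\le|x|\le1/R$,
$$x\cdot\nabla\log(|x|^2\mu_i^k)=2\theta_i+x\cdot\nabla f_i^k-2\sum_ja_{ij}\int\frac{x\cdot(x-y)}{|x-y|^2}\mu_j^k\,dy=2v_i(m)+O(\sqrt\varepsilon+R^{-1}).$$
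For the last step, split the integral into $B_{r_k}$, the disc $|y-x|<\sqrt\varepsilon|x|$, and the rest.

Suppose $v_i(m)\ne0$. With $\varepsilon$ small and $R$ large, the function $e(r)=r\int_{\partial B_r}\mu_i^k$ satisfies $\pm re'\ge|v_i(m)|e$ on this range, with a fixed sign. Thus
$$\int_{r'<|x|<r''}\mu_i^k\le\frac{e(r')+e(r'')}{|v_i(m)|}.$$
Choose $r'\in[Rr_k,2Rr_k]$ and $r''\in[1/(2R),1/R]$ by the mean value theorem. The upper limit of the right side is then at most $C\nu_i(\{R\le|x|\le2R\})$, which tends to $0$ as $R\to\infty$. Hence $\tilde m_i=m_i$.

So $\delta=m-\tilde m$ is supported in $\{i:v_i(m)=0\}$, and
$$0=P(\tilde m)-P(m)=B(\delta)+2\sum d_iv_i(m)\delta_i=B(\delta).$$
Lemma 2.3 gives $\delta=0$. Finally, if $\theta=\mathbf 1$, translate a largest atom, if there is one, to the origin. ∎

**Lemma 2.5.** *In case (C), a bubble whose side atoms lie in $\mathbb Z^n$ satisfies $m\in W_J\cdot m'+\mathbb Z^n$.*

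*Proof.* We may assume $J\ne\emptyset$. All indices below lie in $J$. By (2.3) and Lemma 2.3, there is a simply connected compact group, realized by unitary matrices, whose complexified Lie algebra has Chevalley generators $H_i,E_i,E_i^*$ with
$$[H_j,E_i]=\alpha_i(H_j)E_i=a_{ij}E_i,\qquad[E_i,E_j^*]=\delta_{ij}H_i.$$
On the plane minus the origin and the atoms, define $\xi\in\bigoplus\mathbb RH_j$ by $\alpha_i(\xi)=\frac12\log(\pi\mu_i)$. Then $\Delta\xi=-2\pi\sum\mu_jH_j$. Put $\Phi=\sum e^{\alpha_j(\xi)}E_j$. The unitary connection
$$\mathcal A=(\partial\xi+\Phi)\,dz-(\bar\partial\xi+\Phi^*)\,d\bar z$$
has curvature $-\big(\frac12\Delta\xi+\pi\sum\mu_jH_j\big)\,dz\wedge d\bar z=0$.

Consider circles shrinking to a puncture, or growing to $\infty$. Since $\mu\in L^1$, the Cauchy–Schwarz inequality gives $\oint|\Phi|\to0$ along a sequence of such circles. The integral of the Cartan part of $\mathcal A$ is $2\pi\mathrm i$ times the mean of $r\partial_r\xi$. That mean tends to $\zeta_a$, $\zeta_0$ or $\zeta_\infty$, where
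$$\alpha_i(\zeta_a)=-(Am^a)_i,\qquad\alpha_i(\zeta_0)=v_i(m')-1,\qquad\alpha_i(\zeta_\infty)=v_i(m)-1.$$
By Duhamel's formula, deleting $\Phi$ changes a unitary holonomy by $O(\oint|\Phi|)$. The conjugacy class of the holonomy is closed and, by flatness, independent of the radius. So the holonomy at each puncture is conjugate to the corresponding $\exp(-2\pi\mathrm i\zeta)$.

The holonomies at the side atoms are central, because $\alpha_i(\zeta_a)\in\mathbb Z$. Write $\sigma_j=\int\mu_j$ and $H_\sigma=\sum\sigma_jH_j$, so that $\zeta_\infty=\zeta_0+\sum_a\zeta_a-H_\sigma$. The holonomy of a large circle is the product of the holonomies at the finite punctures. Hence $\exp(2\pi\mathrm i(\zeta_0-H_\sigma))$ is conjugate to $\exp(2\pi\mathrm i\zeta_0)$.

Conjugate elements of a maximal torus are conjugate under the Weyl group. By simple connectivity, the kernel of $\zeta\mapsto\exp(2\pi\mathrm i\zeta)$ is $Q^\vee=\bigoplus\mathbb ZH_j$. Therefore $\zeta_0-H_\sigma\in w\zeta_0+Q^\vee$ for some $w\in W_J$.

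Define $\zeta$ by $\alpha_i(\zeta)=v_i(m')$. All roots are integers on $\zeta-\zeta_0$, so $W_J$ fixes $\zeta-\zeta_0$ modulo $Q^\vee$. Thus $\zeta-H_\sigma\in w\zeta+Q^\vee$. The map $m'+\sigma\mapsto\zeta-H_\sigma$ intertwines the two actions of $W_J$, so $m'+\sigma\in w\cdot m'+\mathbb Z^J$. Adding the side atoms finishes the proof. ∎

**Proof of Theorem A.** The inclusion $W\cdot0\subset\mathcal M(\theta)$ is part of Proposition 3.1 below. We prove the other assertions for $\mathcal N=\mathcal M(\theta)\cap\{|m|\le L\}$.

First take $\theta=\mathbf 1$ and use induction, doubling $L$ at each step. The case $L<1$ is trivial by Lemma 2.2(b). Afterwards take general $\theta$. In both situations, the side atoms given by Lemma 2.4 lie in a set $\mathcal F$ already known to be finite. In case (C) it is also known to lie in $\mathbb Z^n$.

For distinct $m',m\in\mathcal N$, write $m'\to m$ if they are the central atom and the total mass of a bubble with side atoms in $\mathcal F$. Every nonzero $m$ has a predecessor, by Lemma 2.4.

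Every $m'$ has finitely many successors. In case (C) this follows from Lemma 2.5. In case (S), $m-m'-\sum m^a$ lies on a coordinate axis, and $P(m)=0$ leaves at most two choices on each axis.

There is no infinite chain, ascending or descending. Such a chain would be monotone and would converge to some $m^*$. Put $J^*=\{i:v_i(m^*)\le0\}$. Late steps have $|m-m'|<1$, so they have no side atoms. By (2.3) they also have $J\subset J^*$. Now apply Lemma 2.3 to $J^*$.

- In case (C), all late terms lie in one set $W_{J^*}\cdot m^0+\mathbb Z^n$, which is locally finite.
- In case (S), they lie on one line parallel to an axis, on which $P$ has at most two zeros.

Both are impossible.

Thus every element of $\mathcal N$ is reached from $0$ by a finite chain, and $\mathcal N$ is finite by König's lemma. In case (C), the linear parts of $W$ preserve $\mathbb Z^n$. Applying Lemma 2.5 along the chain gives $\mathcal N\subset W\cdot0+\mathbb Z^n$. ∎

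## 3. Counting towers

### Mass series

For a completely continuous map $F$ and an open set $U$, let $\operatorname{ind}(F,U)$ be the fixed point index. It is defined when the fixed points in $\overline U$ form a bounded set that misses $\partial U$. We use its additivity, homotopy, product and commutativity properties [GD]. We also use the following classical theorem (see [IV]).

**(Circle theorem)** Let $S^1$ act continuously by linear isometries on a Banach space. If $F$ is equivariant and $U$ is invariant, then $\operatorname{ind}(F,U)$ equals the index of the restriction of $F$ to the $S^1$-fixed vectors in $U$.

Our maps act on spaces $(L^\kappa)^n$ of densities, with $\kappa\in(1,2]$ so close to $1$ that all weights lie in $L^\kappa$.

Fix $L>0$. Call a family $F_\lambda$, $\lambda\in(0,\infty)^n$, *tame* in an open set $V$ if its fixed points $\mu\in\overline V$ with $|\int\mu|\le L$ have two properties:

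- **(T1)** They are bounded when $\lambda$ ranges over a compact subset of $(0,\infty)^n$.
- **(T2)** For small $\lambda$ they lie in $V$. As $\lambda\to0$, their masses $\int\mu$ uniformly approach a fixed locally finite set.

For $|m|<L$, the integer
$$c(m)=\operatorname{ind}\big(F_\lambda,\;V\cap\{|\textstyle\int\mu-m|<\delta\}\big)$$
is then independent of $\delta$ and $\lambda$, provided first $\delta$ and then $\lambda$ is small. It vanishes off the locally finite set.

We call $\sum c(m)x^m$ the *mass series* of the family. All identities between mass series are understood modulo terms with $|m|\ge L$. The mass series is unchanged by homotopies along which (T1) and (T2) hold uniformly.

### The radial problem

Let $\mathbb D$ be the unit disc, and let $K_{\mathbb D}$ be the integral operator with kernel $2\log\frac{|1-z\bar z'|}{|z-z'|}$. On **radial** densities consider
$$\mu\mapsto\Big(\lambda_i|z|^{2\theta_i-2}\exp(AK_{\mathbb D}\mu)_i\Big)_i.\tag{3.1}$$
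For radial $\mu$ of bounded mass, $K_{\mathbb D}\mu$ is bounded away from the origin. So fixed points are $O(|\lambda|)$ there. By Lemma 2.2, the family is tame in the whole radial space, with limiting masses in $\mathcal M(\theta)$. This remains true, uniformly, if we insert a factor $e^{\pm t|z|^2}$ with $t$ in a bounded interval.

**Proposition 3.1.** *The mass series of (3.1) is $N_\theta$. In particular $W\cdot0\subset\mathcal M(\theta)$.*

*Proof.* Put $s=-\log r$, $y_i(s)=\log(2\pi r^2\mu_i(r))$ and $m(s)=\int_{B_r}\mu$. Fixed points correspond to solutions on $[0,\infty)$ of
$$\dot m_i=-e^{y_i},\qquad\dot y=-2v(m),\qquad y_i(0)=\log(2\pi\lambda_i),\tag{3.2}$$
with $m(\infty)=0$. We are free to choose how $\lambda$ tends to zero. We take $y(0)=-T\omega+O(1)$, with $\omega\in(0,\infty)^n$ generic and $T\to\infty$.

**Step 1: a billiard.** Fix a vector $m$. Let a point start at $-\omega$ and move in $(-\infty,0]^n$ with velocity $-2v(m)$. When it reaches the face where the $i$-th coordinate vanishes, replace $m$ by $s_i\cdot m$. At such a collision $v_i(m)<0$, so $m_i$ decreases and $v_i$ changes sign.

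For almost every $\omega$, each collision involves only one face. To see this, fix the sequence of faces met so far. The collision point depends linearly on $\omega$. This linear map is onto the hyperplane of the face, because each segment is transverse to the faces at its ends. So meeting a second face at the same time confines $\omega$ to a hyperplane, and there are countably many such hyperplanes. Fix $\omega$ outside them.

**Step 2: solutions follow the billiard.** Let $\sigma$ be a time that is not a collision time and is preceded by finitely many collisions, each with one face. We claim that if $y(0)/T\to-\omega$ and $m(0)\to m$, then the solution of (3.2) exists on $[0,T\sigma]$, and $(y(T\sigma)/T,\,m(T\sigma))$ tends to the state of the billiard at time $\sigma$.

Between collisions all $e^{y_i}$ are exponentially small in $T$, so the claim propagates there. Consider a collision at time $\sigma_0$ with face $i$ and incoming value $v_i=-c<0$. Work in the window $|s/T-\sigma_0|\le\beta$, with $\beta$ small.

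As long as $m(s)$ stays within $c+1$ of its incoming value, the $e^{y_j}$ with $j\ne i$ are exponentially small. So those $m_j$ change by $o(1)$, and
$$\dot y_i=-2v_i,\qquad\dot v_i=2e^{y_i}+O(e^{-c'T}),\qquad v_i^2+2e^{y_i}=c^2+o(1).$$
The last identity bounds $y_i$ above and shows that $m_i$ changes by at most $c+o(1)$. Hence the assumption on $m(s)$ persists through the window.

For $R$ large, $y_i$ rises to $-R$ at speed $2c+O(e^{-R})+o(1)$. By continuous dependence, it then follows the exact solution
$$v_i=c\tanh c(s-s_0),\qquad e^{y_i}=\frac{c^2}{2\cosh^2c(s-s_0)}\tag{3.3}$$
for a bounded time, until it returns to $-R$. After that it descends at speed $2c+O(e^{-R})+o(1)$. Letting $T\to\infty$ and then $R\to\infty$ proves the claim.

In the variable $r$, (3.3) reads $8\pi\mu_i=2\alpha^2r_0^\alpha r^{\alpha-2}(r_0^\alpha+r^\alpha)^{-2}$, with $\alpha=2c$ and $r_0=e^{-s_0}$. So the solution is a tower of the singular Liouville bubbles of [F], with one bubble per collision.

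**Step 3: masses outside $W\cdot0$ do not occur.** Suppose there are fixed points, for some sequence $T\to\infty$, whose masses tend to $m$. Let $m=m^0,m^1,\dots$ be the successive masses of the billiard.

Each $m^l$ is the limit of $m(T\sigma)$ for all $\sigma$ in an open interval. Blowing up at the radius $e^{-T\sigma}$ shows that $m^l\in\mathcal M(\theta)$. This set is locally finite and $|m^l|$ strictly decreases, so there are finitely many collisions.

The last mass satisfies $v\ge0$, since otherwise there would be another collision. By Lemma 2.2(b) it is $0$. Thus $m\in W\cdot0$. So $c(m)=0$ for all other $m$.

**Step 4: the shooting degree.** Let $m=w\cdot0$. By (1.2), each collision lowers the length by one, and collisions continue until the mass is $0$. So there are $\ell(w)$ collisions, and their composition is $w^{-1}$.

Let $\tilde m$ range over a small closed ball about $m$. The billiard starting from $\tilde m$ meets the same faces. It ends with mass $w^{-1}\cdot\tilde m$, at which $v>\theta/2$.

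By Step 2, for large $T$ the solution of (3.2) with $m(0)=\tilde m$ reaches a state with $y\le-c'T\mathbf 1$ and $v>\theta/2$. From there it exists for all time, and $e^y$ decays exponentially. Hence $\Psi_T(\tilde m)=m(\infty)$ is a $C^1$ map, and $\Psi_T(\tilde m)\to w^{-1}\cdot\tilde m$ uniformly on the ball.

The Brouwer degree of $\Psi_T$ at $0$ is therefore $(-1)^{\ell(w)}$. Its zeros correspond exactly to the fixed points with mass in the ball.

**Step 5: the shooting degree equals the index.** By commutativity, we may compute the index using the potential $AK_{\mathbb D}\mu\in C([0,\infty];\mathbb R^n)$ as the unknown. At a fixed point put $E=\operatorname{diag}(e^{y_i})$ and
$$(\mathcal V\varphi)(s)=2A\int_s^\infty\!\!\int_{s'}^\infty E\varphi .$$
The linearization of the identity minus the map is $\varphi\mapsto\varphi+\mathcal V\varphi-(\mathcal V\varphi)(0)$.

The Volterra operator $\mathcal V$ is compact with spectral radius zero, so $I+\mathcal V$ has degree $1$. Composing the linearization with $(I+\mathcal V)^{-1}$ gives the identity minus an operator with values in the constants. On the constants this composition is the matrix
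$$\Pi a=\varphi(0),\qquad\text{where }\varphi+\mathcal V\varphi=a\in\mathbb R^n.$$
So the local index is $\operatorname{sgn}\det\Pi$ whenever $\Pi$ is invertible.

The matrix $\Pi$ is the derivative of the smooth map sending $\lim_{s\to\infty}(y+2\theta s)$ to $y(0)$, for solutions with $m(\infty)=0$. By Sard's theorem we may take $y(0)=-T\omega+O(1)$ to be a regular value of this map. Then $\Pi$ is invertible at every fixed point.

The linearization of (3.2) is $\dot\varphi=2A\psi$, $\dot\psi=-E\varphi$. For any two of its solutions, $\sum_id_i(\varphi_i\tilde\psi_i-\psi_i\tilde\varphi_i)$ is constant. Take $(\varphi,\psi)(\infty)=(a,0)$ and $(\tilde\varphi,\tilde\psi)(0)=(0,b)$. Here $\psi$ decays exponentially and $\tilde\varphi$ grows at most linearly. Comparing $s=0$ with $s=\infty$ gives
$$\sum d_i(\Pi a)_ib_i=\sum d_ia_i(D\Psi_T\,b)_i.$$
Hence $\det\Pi=\det D\Psi_T$. Summing over the zeros of $\Psi_T$ gives $c(w\cdot0)=(-1)^{\ell(w)}$. ∎

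This completes the proof of Theorem A.

## 4. Compactness and reduction to small $\lambda$

Let $X=L^\kappa(M)^n$, and let $K$ be the operator with kernel $4\pi G$. Define
$$F_\lambda(\mu)_i=\lambda_ih_i\exp(AK\mu)_i.$$
In isothermal coordinates, $4\pi G+2\log|z-z'|$ is smooth. So fixed points $\mu^k=F_{\lambda^k}(\mu^k)$ of bounded mass, written as densities for $dz$, form a $\theta_p$-sequence near $p\in S$ and a $\mathbf 1$-sequence elsewhere. Moreover $f_i^k=\log\lambda_i^k+O(1)$.

If $\lambda^k\to\lambda^\infty\in[0,\infty)^n$ and $\mu^k\to\nu$, Lemma 2.2 gives three facts:

1. The sum of the atoms of $\nu$ lies in $\Sigma$. If there are no atoms, $\mu^k$ is bounded in $X$.
2. If there is an atom, then $\lambda_i^\infty=0$ for some $i$.
3. If $\lambda_i^\infty=0$, then $\nu_i$ is purely atomic.

Hence $F_\lambda$ is tame in $X$. Let $Z=\sum c(m)x^m$ be its mass series.

By (BM), fixed points of small mass satisfy $\|\mu\|_X\le C|\lambda|$. Deforming $\lambda$ to $0$ shows that $c(0)=1$. Also, $Z$ is unchanged when every $h_i$ is multiplied by $e^{tf}$ with $f$ smooth, because tameness is uniform for $t$ in bounded intervals.

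**Proposition 4.1.** *Let $\rho$ be non-critical, $b=\rho/4\pi$ and $L>|b|$. Then the solutions of (1.1) are bounded and $\deg(\rho)=\sum_{m<b}c(m)$.*

*Proof.* Put $I_i(\mu)=\int h_i\exp(AK\mu)_i$. For $s>0$ define
$$\mathcal T_s(\mu)_i=\min\{s,\;b_i/I_i(\mu)\}\;h_i\exp(AK\mu)_i.$$
By Jensen's inequality, $I_i\ge\exp\int\log h_i>0$. So for large $s$ the minimum is always $b_i/I_i$. Then $\mu=\mathcal T_s(\mu)$ is (1.1) for $u=AK\mu$, and the two indices agree by commutativity.

For each $s_0>0$, the fixed points of the maps $\mathcal T_s$ with $s\ge s_0$ are bounded. Otherwise take an unbounded sequence. Its masses are at most $b$, and the coefficients $\lambda_i^k=\min\{s_k,b_i/I_i\}$ are bounded. By facts 1 and 2, $\lambda_i^k\to0$ for some $i$, along a subsequence.

For large $k$ we then have $\lambda_i^k=b_i/I_i$, that is, $\int\mu_i^k=b_i$. By facts 1 and 3, the sum $m\in\Sigma$ of the atoms satisfies $m\le b$ and $m_i=b_i$. This contradicts non-criticality. So the solutions of (1.1) are bounded, and $\deg(\rho)=\operatorname{ind}(\mathcal T_s,X)$ for every $s>0$.

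As $s\to0$, the masses of the fixed points approach $\Sigma\cap\{m\le b\}$. By non-criticality this set equals $\Sigma\cap\{m<b\}$. So for small $s$, every fixed point has $sI_i<b_i$ for all $i$, and $\mathcal T_s=F_{s\mathbf 1}$ near it. Conversely, every fixed point of $F_{s\mathbf 1}$ with mass less than $b$ is fixed by $\mathcal T_s$. Additivity of the index finishes the proof. ∎

## 5. Localization and proof of Theorem B

It remains to compute $Z$. Fix $L$.

**Step 1: a Morse function.** Choose a Morse function $f$ having a local maximum at each point of $S$. We may assume that its critical points $q$ have neighbourhoods $D_q$ with disjoint closures and isothermal coordinates $z:\overline{D_q}\to\overline{\mathbb D}$ in which
$$f=f(q)+Q_q(z),\qquad Q_q\in\{-|z|^2,\ |z|^2,\ \operatorname{Re}z^2\}.$$
To arrange this, compose $f$ with a diffeomorphism, supported near the critical points, that matches Morse charts with isothermal charts. Then rescale the charts and $f$.

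Put $\theta_q=\mathbf 1$ for $q\notin S$. Let $M_r$ be the complement in $M$ of the discs $\{|z|<r\}\subset D_q$.

**Step 2: a decoupling homotopy.** Let $K_1$ have the kernel of $K_{\mathbb D}$ on each $D_q\times D_q$, and kernel zero elsewhere. Define $h_i^1$ by $h_i^1\,d\mathrm{vol}=|z|^{2\theta_{q,i}-2}e^{tQ_q}\,dz$ on $D_q$, and $h_i^1=0$ off the discs. For $\sigma\in[0,1]$ put
$$K_\sigma=(1-\sigma)K+\sigma K_1,\qquad F^\sigma_\lambda(\mu)_i=\lambda_i\big((1-\sigma)h_ie^{tf}+\sigma h_i^1\big)\exp(AK_\sigma\mu)_i.$$
Let $V=\{\mu:\int_{M_{1/4}}|\mu|<\varepsilon_1\}$, with $\varepsilon_1=\varepsilon_1(A)$ small. We prove three estimates for fixed points of mass at most $L$.

On $D_q$, a fixed point has the form (2.1) with $f_i=tQ_q+\tilde f_i$. On compact subsets, $\nabla\tilde f_i$ is bounded independently of $t$, $\sigma$ and $\lambda$. Indeed, the regular parts of the kernels have bounded gradients there. The remaining factor of the weight has the form $ag+a'$, with $g$ a fixed positive smooth function and $a,a'\ge0$ constants, and $|\nabla\log(ag+a')|\le|\nabla\log g|$.

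Apply (2.2) with $Y=\eta\nabla Q_q$, where $\eta\ge0$ is a cutoff equal to $1$ on $|z|\le1/2$. Every term is bounded by a constant $C_L$, except $t\sum d_i\int\eta|\nabla Q_q|^2\mu_i$. Since $|\nabla Q_q|^2=4|z|^2$,
$$\int_{D_q\cap\{1/4\le|z|\le1/2\}}|\mu|\le C_L/t.\tag{5.1}$$
For $\sigma=0$, the same argument works with $Y=\eta\nabla f$ in finitely many charts that cover $M_{1/4}$ and avoid the critical points. It gives
$$\int_{M_{1/4}}|\mu|\le C_L/t\qquad(\sigma=0).\tag{5.2}$$
Finally, $|K_\sigma(x,y)|\le2|\log\operatorname{dist}(x,y)|+C$. The mass outside $M_{1/4}$ has bounded potential on $M_{1/3}$. So (BM) gives
$$\|\mu\|_{L^2(M_{1/3})}\le C_{L,t}|\lambda|\qquad(\mu\in\overline V).\tag{5.3}$$

Fix $t$ large. We check that $F^\sigma_\lambda$ is tame in $V$, uniformly in $\sigma$.

- For $\lambda$ in a compact set, Lemma 2.2(c) excludes atoms in the discs. Then Lemma 2.2(a) and (5.3) give (T1).
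- By (5.1) and (5.3), the mass in $M_{1/4}$ is at most $C_L/t+C_{L,t}|\lambda|$. This is less than $\varepsilon_1$ for small $\lambda$. By (5.3) and Lemma 2.2(c), limits as $\lambda\to0$ are purely atomic, with total mass in $\Sigma$. This gives (T2).

By (5.2), restricting to $V$ loses no fixed points at $\sigma=0$. Therefore $Z$ is the mass series of $F^1_\lambda$ in $V$.

**Step 3: the product.** The map $F^1_\lambda$ is the Cartesian product of the zero map off the discs and the disc maps
$$\mu\mapsto\Big(\lambda_i|z|^{2\theta_{q,i}-2}e^{tQ_q}\exp(AK_{\mathbb D}\mu)_i\Big)_i\qquad\text{on }L^\kappa(\mathbb D)^n.$$
By the same estimates, each disc map is tame in $V_q=\{\int_{|z|>1/4}|\mu|<\varepsilon_1\}$. Let $Z_q$ be its mass series.

For $t$ large and then $\lambda$ small, each fixed point in $V_q$ of mass at most $L$ has mass in $|z|>1/4$ less than $\varepsilon_1$ divided by the number of critical points. So among densities of total mass at most $L$, the fixed points of $F_\lambda^1$ in $V$ are exactly the tuples of fixed points in the $V_q$. Additivity and the product property give
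$$Z=\prod_qZ_q.$$

**Step 4: extrema.** If $Q_q=\pm|z|^2$, the disc map commutes with rotations. By the circle theorem we may restrict it to radial densities. For small $\lambda$, all radial fixed points of mass at most $L$ lie in $V_q$. In the radial class we can deform $t$ to $0$, as noted before Proposition 3.1. Hence $Z_q=N_{\theta_q}$.

**Step 5: saddles.** All saddles give the same disc map, and so the same series $Z_*$. If $f$ has $k_0$ extrema and $k_1$ saddles, then
$$Z=N_{\mathbf 1}^{\,k_0-|S|}\,Z_*^{\,k_1}\prod_{p\in S}N_{\theta_p}.$$
Repeat the construction with a Morse function having one more maximum and one more saddle, using one value of $t$ large enough for both functions. This gives $Z=Z\,N_{\mathbf 1}Z_*$. Since $Z$ has constant term $1$, it is invertible, and so $Z_*=N_{\mathbf 1}^{-1}$.

Now $k_0-k_1=\chi$, and $L$ was arbitrary. Therefore
$$Z=N_{\mathbf 1}^{\,\chi-|S|}\prod_{p\in S}N_{\theta_p}.$$
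Together with Proposition 4.1, this proves Theorem B. ∎

## 6. Proofs of the corollaries

**Corollary C.** Let $\mathfrak g(A)$ be the Kac–Moody algebra of $A$, with simple roots $\alpha_i$, and set $x_i=e^{-\alpha_i}$. Regard $\theta$ as a weight with $\langle\theta,\alpha_i^\vee\rangle=\theta_i$. Then $N_\theta=\sum_w(-1)^{\ell(w)}e^{w\theta-\theta}$. The Weyl–Kac denominator and character formulas [K, §10.4] state that
$$N_{\mathbf 1}=\prod_{\alpha>0}(1-e^{-\alpha})^{\operatorname{mult}\alpha},\qquad N_{\mathbf 1+\gamma}/N_{\mathbf 1}=e^{-\gamma}\operatorname{ch}L(\gamma),$$
where $L(\gamma)$ is the irreducible module with dominant integral highest weight $\gamma$. Hence
$$Z=\prod_{\alpha>0}(1-e^{-\alpha})^{\chi\operatorname{mult}\alpha}\;\prod_{p\in S}e^{-\gamma_p}\operatorname{ch}L(\gamma_p).$$
For $\chi\le0$, all coefficients are nonnegative and the constant term is $1$. By Theorem A, $\Sigma\subset\mathbb Z^n$, so $\rho$ is non-critical. Thus $\deg(\rho)\ge1$. ∎

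**Corollary D.** Take
$$A=\begin{pmatrix}2&-2/\tau\\-2\tau&2\end{pmatrix},\qquad(d_1,d_2)=(\tau^2,1),\qquad\rho=\tfrac12(\Lambda_1,\tau^2\Lambda_2).$$
This is case (S). For $\tau\in\{\frac12,1,2\}$ it is also case (C). The fixed point map of (1.1) takes values in the subspace $u_2=-\tau u_1$, and on that subspace it is the map of the scalar equation. So the two degrees agree.

It remains to compute $N_{\mathbf 1}$. Apply $s_1,s_2,s_1,\dots$ to $0$. By induction, the $j$-th reflection adds $j+(j-1)/\tau$ to $m_1$ if $j$ is odd, and adds $j\tau+j-1$ to $m_2$ if $j$ is even. These increments are half the exponents $\alpha_j$ of [F] with $\alpha_1=2$.

After either $2k-1$ or $2k$ reflections, $m_1=k^2+k(k-1)/\tau$. The corresponding values of $m_2$ are $(k-1)^2+\tau k(k-1)$ and $k^2+\tau k(k+1)$. These give the terms with $k\ge1$ of the stated series. The identity and the sequences beginning with $s_2$ give the terms with $k\le0$. ∎

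As a check, take $\tau=1$, $M=S^2$ and $\Lambda_1\in(8\pi,16\pi)$. For $\Lambda_2\in(8k\pi,8(k+1)\pi)$ with $k=0,1,2,3$, the formula gives the degrees $-1,-1,0,2$, in agreement with [JWY].
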